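# The growth of branching random walks on arbitrary non-amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dussaule, Wang and Yang proved that on a relatively hyperbolic group the upper growth rate of the trace of a transient symmetric branching random walk equals the growth rate of the Green function. We prove this on every finitely generated non-amenable group, with a true limit and including the critical parameter. We also prove that the growth rate is continuous at the critical parameter. Below that parameter we find the dimension of the full limit set in every non-trivial Floyd boundary. Along the way we show that return probabilities on every non-amenable group are at most $\rho^t t^{-3/2+o(1)}$.

## 1. Introduction

Throughout, $\Gamma$ is a non-amenable group with identity $o$ and a fixed finite symmetric generating set. We write $|x|$ for the word length, $B_n$ and $S_n$ for the ball and sphere of radius $n$, and $v=\lim n^{-1}\log\#B_n$.

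Let $\mu$ be a symmetric probability measure whose support is finite and generates $\Gamma$. Let $\mu^t$ be its $t$-th convolution power, $\rho$ its spectral radius, and $R=1/\rho$. By Kesten's theorem, $R>1$. For $1\le r\le R$ put
$$G_r(A)=\sum_{t\ge0}r^t\mu^t(A),\qquad \omega(r)=\limsup_{n\to\infty}\frac1n\log G_r(S_n).$$

The branching random walk starts with one particle at $o$. Particles have independent numbers of children, with a common law on $\{0,1,2,\dots\}$ of mean $r\in(1,R]$. We assume no further moments. Each child makes an independent $\mu$-step from the position of its parent. The *trace* $\mathcal P$ is the set of points ever occupied, and $M_n=\#(\mathcal P\cap S_n)$.

### Previous results

The growth of the trace was determined on trees by Liggett [14] and Hueter–Lalley [9], and on hyperbolic groups by Sidoravicius–Wang–Xiang [15]. See [2] for free products, and [11, 12] for recent work on hyperbolic and free groups.

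The most general result we know is due to Dussaule, Wang and Yang [4, Theorems 1.1 and 1.2]. For non-elementary **relatively hyperbolic** groups they prove that:

- almost surely, $\limsup n^{-1}\log M_n=\omega(r)$;
- $\omega$ is continuous, increasing and at most $v/2$;
- the limit set in the Bowditch boundary has dimension $\omega(r)/\log(1/\lambda)$, for the shortcut metric of parameter $\lambda\in[\lambda_0,1)$.

They leave open the dimension of the full limit set in the Floyd boundary. In [5] they show that $\omega$ is continuous below $R$ on every group, and describe continuity at $R$ as "a difficult problem in general".

### New results

**Theorem A.** *Let $\Gamma$ be any finitely generated non-amenable group.*

1. *For $1\le r\le R$,*
$$\omega(r)=\lim_{n\to\infty}\frac1n\log G_r(S_n)=\sup_{t,n\ge1}\frac1n\log\big(r^t\mu^t(B_n)\big).$$
*The function $\omega$ is continuous and strictly increasing on the closed interval $[1,R]$, and $\omega\le v/2$. Moreover $G_r(B_n)\le\exp(n\omega(r)+Cn^{3/4}\log n)$ for $n\ge2$, with $C$ independent of $r$.*

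2. *For $1<r\le R$, almost surely on survival,*
$$\lim_{n\to\infty}\frac1n\log M_n=\omega(r).$$

This removes the geometric hypothesis from [4, Theorem 1.1] and replaces the upper limit by a limit. It applies, for example, to $F_2\times F_2$, $\mathrm{SL}_3(\mathbb Z)$ and non-amenable torsion groups. The class of groups cannot be enlarged, since $(1,R]$ is empty for amenable groups.

For $0<\lambda<1$, give each edge $\{x,y\}$ of the Cayley graph the length $\lambda^{\min(|x|,|y|)}$. Let $\delta$ be the resulting path metric on $\Gamma$, and $\overline\Gamma$ the completion, which is compact. The *Floyd boundary* is $\partial_\lambda\Gamma=\overline\Gamma\setminus\Gamma$. Let $\Lambda$ be the set of all accumulation points of $\mathcal P$ in $\partial_\lambda\Gamma$.

**Theorem B.** *Suppose that $\partial_\lambda\Gamma$ has at least three points. For $1<r<R$, almost surely on survival, the Hausdorff and box dimensions of $\Lambda$ both equal $\omega(r)/\log(1/\lambda)$. For $r=R$, almost surely on survival, this number is a lower bound for the Hausdorff dimension.*

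For $r<R$ this settles the Floyd boundary problem of [4], without assuming relative hyperbolicity. We do not prove the upper bound at $r=R$.

The critical case of Theorem A relies on the following estimate.

**Theorem C.** *There is $C$ such that, for all $t\ge16$ and $x\in\Gamma$,*
$$\mu^t(x)\le\rho^t\,t^{-3/2}\exp\big(C(\log t)^{3/4}\log\log t\big).$$

A folklore conjecture predicts $\mu^t(o)=O(\rho^tt^{-3/2})$; see Tang [16]. It is known in special cases, including hyperbolic groups [6], where it is sharp. The best general bound we know of is $t\rho^{-t}\mu^t(o)\to0$. Theorem C gives the conjectured exponent, but not the conjecture itself.

### Method

In [4] and [6], supermultiplicativity is obtained by joining two paths with a short connecting element, and negative curvature locates the junction. We show that on any non-amenable group a *random* connecting element can be located up to a small entropy (Proposition 2.1). This is the main new ingredient.

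Spreading an entropy budget over many scales is a familiar device; see [8, 17]. Lemma 2.2 is a weighted inequality of Loomis–Whitney type. Embedded Galton–Watson processes are used as in [9], and the Cantor set of Section 6 is in the spirit of Bishop–Jones [1].

### Conventions and standard facts

Constants $C,c>0$ may change from line to line. In Sections 3 and 4 they depend only on $\Gamma$, its generating set and $\mu$. Fix an integer $d$ with $\operatorname{supp}\mu\subset B_d$.

Let $\pi$ be the right regular representation on $\ell^2(\Gamma)$. For a probability measure $\kappa$, write $\|\kappa\|$ for the norm of $\pi(\kappa)=\sum_s\kappa(s)\pi(s)$. Thus $\|\mu^k\|=\rho^k$.

Put $u_t=R^t\mu^t$. The operator $R\pi(\mu)$ is a self-adjoint contraction, so $\|u_t\|_2$ is non-increasing. By Cauchy–Schwarz,
$$u_t(x)\le\|u_s\|_2^2=u_{2s}(o)\le1\qquad(t\ge2s).\tag{1}$$
By a theorem of Guivarc'h, $G_R(o)<\infty$; see [19, Theorem 7.8].

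We also use Carne's estimate [3] in its $\ell^2$ form:
$$\|u_t\mathbf 1_{\{|x|>dD\}}\|_2\le2e^{-D^2/(2t)}\qquad(t\ge1,\ D>0).\tag{2}$$
Indeed, $z^t=\mathbb E\,\mathcal T_{|\xi_t|}(z)$, where $\mathcal T_j$ is the $j$-th Chebyshev polynomial and $\xi_t$ is simple random walk on $\mathbb Z$. The vector $\mathcal T_j(R\pi(\mu))\mathbf 1_o$ has norm at most $1$ and is supported in $B_{dj}$. So the left side of (2) is at most $\mathbb P(|\xi_t|>D)$.

We write $H$ for Shannon entropy, with natural logarithms. If $W$ takes values in a countable set $\mathcal W$ with positive summable weights $w$, Gibbs' inequality states that
$$H(W)+\mathbb E\log w(W)\le\log w(\mathcal W),\tag{3}$$
with equality when the law of $W$ is proportional to $w$. For probability measures $P,Q$ and an event $E$, data processing for relative entropy gives
$$P(E)\log\frac1{Q(E)}\le D_{\rm KL}(P\|Q)+\log2.\tag{4}$$

## 2. Locating an inserted letter

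Let $\kappa$ be a probability measure on $\Gamma$ with finite support $\Sigma$. A *word* is a finite sequence of *letters* from $\Sigma$, with no cancellation performed. We write $\operatorname{len}\alpha$ for the length of a word and $\bar\alpha\in\Gamma$ for its product.

**Proposition 2.1.** *Let $N\ge2$ and $1\le T\le2^{N^4}$ be integers, and suppose that $\|\kappa\|\le2^{-8N^3}$. Let $\alpha,g,\beta$ be independent, where $\alpha$ is a random word of length less than $T$, $g$ is a letter with law $\kappa$, and $\beta$ is a random word of length at least $T$. Let $Y=(Y_1,\dots,Y_T)$ be the first $T$ letters of $\alpha g\beta$, and let $J=\operatorname{len}\alpha+1$. Then*
$$H(J\mid Y)\le\log\big(1+H(\bar\alpha)\big)+C_0N^3\log N,$$
*where $C_0$ is an absolute constant.*

The laws of $\alpha$ and $\beta$ are otherwise arbitrary. The idea of the proof is that every plausible location of $g$ carries a letter that can be resampled. After many such letters, non-amenability prevents the partial products from returning to the set where $\bar\alpha$ lies.

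A *line* in $\Sigma^N$ is a set obtained by fixing all coordinates but one. Each line carries a copy of $\kappa$.

**Lemma 2.2.** *Let $\sigma$ be a finite measure on $\Sigma^N$, let $F\subset\Sigma^N$, and let $K>0$. Suppose that for every $y\in F$ and every $a\le N$, the line $\mathsf l$ through $y$ in direction $a$ satisfies $\sigma(y)\le K\kappa(y_a)\sigma(\mathsf l)$. Then*
$$\sigma(F)\le NK\,\kappa^{\otimes N}(F)^{1/N}\,\sigma(\Sigma^N).$$

*Proof.* Take $\varepsilon>\kappa^{\otimes N}(F)^{1/N}$. If a non-empty set has $\kappa$-measure at least $\varepsilon$ on every line that it meets, then its $\kappa^{\otimes N}$-measure is at least $\varepsilon^N$. This follows by induction on $N$, slicing according to the last coordinate.

Hence every non-empty subset of $F$ meets some line in a non-empty set of $\kappa$-measure less than $\varepsilon$. Starting from $F$, remove such intersections until nothing is left. A removal along $\mathsf l$ discards $\sigma$-mass at most $K\varepsilon\sigma(\mathsf l)$, and no line is used twice. Since $\sum_{\mathsf l}\sigma(\mathsf l)=N\sigma(\Sigma^N)$, we get $\sigma(F)\le NK\varepsilon\sigma(\Sigma^N)$. Now let $\varepsilon$ decrease to $\kappa^{\otimes N}(F)^{1/N}$. ∎

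*Proof of Proposition 2.1.* Put
$$b=2^N,\qquad K=b^N=2^{N^2},\qquad m=N^3,\qquad L=b^m=2^{N^4}\ge T.$$

**Step 1. Reduction to an almost uniform endpoint.** Let $q$ be the law of $\bar\alpha$, and let $Z=\lfloor-\log q(\bar\alpha)\rfloor$. Geometric laws maximise entropy on the non-negative integers for a given mean. Therefore
$$H(Z)\le1+\log(1+\mathbb EZ)\le1+\log(1+H(\bar\alpha)).$$
We have $H(J\mid Y)\le H(Z)+H(J\mid Y,Z)$, and conditioning on a value of $Z$ preserves the hypotheses. So it suffices to prove $H(J\mid Y)=O(N^3\log N)$ when $\bar\alpha$ takes values in a finite set $X$ and
$$\mathbb P(\bar\alpha=x)\le3/\#X\qquad(x\in X).$$
We assume this from now on.

**Step 2. Linked intervals.** Define
$$\Phi(z)=\frac{\#\{x\in X:xz\in X\}}{\#X}=\frac{\langle\pi(z)\mathbf 1_X,\mathbf 1_X\rangle}{\#X}.$$
Call an integer interval $[s,t]$ *linked* in a word $y$ if $\Phi(y_s\cdots y_t)\ge L^{-2}$. We claim that, with probability at least $1-3/L$,
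$$[J,t]\text{ is linked in }Y\text{ whenever }J\le t\le T\text{ and }Y_1\cdots Y_t\in X.\tag{5}$$
To see this, condition on $(g,\beta)$. Let $z_1,\dots,z_T$ be the products of the first $T$ non-empty prefixes of $g\beta$. Independence gives $\mathbb P(\bar\alpha z_i\in X)\le3\Phi(z_i)$. Summing over the indices $i$ with $\Phi(z_i)<L^{-2}$ proves the claim.

**Step 3. Scales.** For $0\le i\le m$, the *blocks of level $i$* are the non-empty integer intervals $(ab^i,(a+1)b^i]\cap[1,T]$ with $a\in\mathbb Z$. Each block of level $i+1$ is a union of at most $b$ blocks of level $i$, called its *children*.

Let $I_i$ be the block of level $i$ containing $J$. Thus $I_0=\{J\}$ and $I_m=[1,T]$. Writing $Y_I$ for the restriction of $Y$ to $I$, put
$$h_i=H(J\mid I_i,Y_{I_i}),\qquad \eta_i=h_i-H(J\mid I_i,Y_{I_{i+1}}).$$
Given $I_{i+1}$, the block $I_i$ has at most $b$ possible values. So $h_{i+1}\le\log b+h_i-\eta_i$. Since $h_0=0$ and $h_m\ge0$,
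$$\sum_{i<m}\eta_i\le m\log b.\tag{6}$$

**Step 4. The true block is usually active.** Fix $i<m$. Let $U$ be a block of level $i+1$ with $\mathbb P(J\in U)>0$, and let $p$ be the law of $Y_U$ given $J\in U$. For a child $I$ of $U$, a position $j\in I$ and $y\in\Sigma^U$, put
$$\theta_j(y)=\mathbb P(J=j\mid J\in I,\ Y_I=y_I),$$
with value $0$ if the conditioning event is null. Then $\theta_j$ depends only on $y_I$, and $\sum_{j\in I}\theta_j\le1$.

Let $y^{j,s}$ be $y$ with its letter at $j$ replaced by $s$. Call $j$ *free* in $y$ if
$$p(y)\theta_j(y)\le K\kappa(y_j)\sum_{s\in\Sigma}p(y^{j,s})\theta_j(y^{j,s}).\tag{7}$$
Call the child $I$ *active* in $y$ if
$$\sum_{j\in I,\ j\text{ free in }y}\theta_j(y)\ge1/K.$$
We apply these definitions with $U=I_{i+1}$ and $y=Y_U$.

For any function $f\ge0$ on $\Sigma$, the set $\{s:f(s)>K\kappa(s)\sum f\}$ has $\kappa$-measure at most $1/K$. Given $J=j$ and all the other letters of $Y$, the letter $Y_j$ has law $\kappa$. Hence $\mathbb P(J\text{ is not free})\le1/K$.

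Given $(I_i,Y_{I_{i+1}})$, draw $\tilde J\in I_i$ with probabilities $\theta_j(Y_{I_{i+1}})$. By the definition of an active child,
$$\mathbb P(\tilde J\text{ is free and }I_i\text{ is not active})\le1/K.$$
The relative entropy of the law of $(I_i,Y_{I_{i+1}},J)$ with respect to that of $(I_i,Y_{I_{i+1}},\tilde J)$ is exactly $\eta_i$. So (4) gives
$$\mathbb P(I_i\text{ is not active})\le\frac1K+\frac{\eta_i+\log2}{\log K}.\tag{8}$$

**Step 5. Linked intervals contain few active children.** For $U$ and $p$ as above, we claim that
$$p\{y:\text{some linked subinterval of }U\text{ contains }N\text{ active children}\}\le1/K.\tag{9}$$

Fix distinct children $I^1,\dots,I^N$, listed from left to right. Let $E$ be the set of $y$ in which some linked subinterval of $U$ contains all of them. Let $E^*$ be the set of $y\in E$ in which all of them are active.

Fix positions $j_a\in I^a$ for $a\le N$, and fix all letters of $y$ outside these positions. The remaining letters range over a copy of $\Sigma^N$, which we call a fibre. On this fibre, the product over a given interval containing the $N$ children has the form
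$$z_0\,y_{j_1}z_1\cdots y_{j_N}z_N$$
with fixed $z_a\in\Gamma$. The $\kappa^{\otimes N}$-average of $\Phi$ at this product is
$$\frac{\langle\pi(z_0)\pi(\kappa)\pi(z_1)\cdots\pi(\kappa)\pi(z_N)\mathbf 1_X,\mathbf 1_X\rangle}{\#X}\le\|\kappa\|^N.$$
There are at most $L^2$ intervals. By Markov's inequality, the part of $E$ in the fibre has $\kappa^{\otimes N}$-measure at most
$$L^4\|\kappa\|^N\le\big(2^{-4N^3}\big)^N.$$

Give the fibre the measure $\sigma(y)=p(y)\prod_a\theta_{j_a}(y)$. Let $F$ be the set of $y\in E$ in the fibre for which every $j_a$ is free. For $a'\ne a$, the factor $\theta_{j_{a'}}$ does not depend on the letter at $j_a$. So (7) gives the hypothesis of Lemma 2.2, and
$$\sigma(F)\le NK2^{-4N^3}\sigma(\text{fibre}).$$

Sum this inequality over all fibres and all $(j_1,\dots,j_N)$. The masses $\sigma(\text{fibre})$ add up to
$$\sum_yp(y)\prod_a\sum_{j\in I^a}\theta_j(y)\le1.$$
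The masses $\sigma(F)$ add up to
$$\sum_{y\in E}p(y)\prod_a\ \sum_{j\in I^a,\ j\text{ free in }y}\theta_j(y)\ge K^{-N}p(E^*).$$
Thus $p(E^*)\le NK^{N+1}2^{-4N^3}$. There are at most $b^N=K$ choices of the children, and $NK^{N+2}2^{-4N^3}\le1/K$ for $N\ge2$. This proves (9).

**Step 6. Decoding.** Given $Y$ and $U=I_{i+1}$, let $\tau$ be the largest $t\in U$ with $Y_1\cdots Y_{t-1}\in X$. The position $J$ has this property, so $\tau\ge J$. Make a list consisting of the child containing $\tau$ and the last $N$ active children before it, or all of them if there are fewer than $N$.

Suppose that (5) holds, that $I_i$ is active, and that the event in (9) does not occur. Then $I_i$ is on the list. Indeed, if $\tau\notin I_i$, then $[J,\tau-1]$ is linked. It contains every child strictly between $I_i$ and the child containing $\tau$, so at most $N-1$ of those children are active.

Since $3/L\le1/K$, the list misses $I_i$ with probability at most
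$$\varepsilon_i=\frac3K+\frac{\eta_i+\log2}{\log K}.$$
Revealing first whether $I_i$ is on the list, we obtain
$$H(I_i\mid I_{i+1},Y)\le\log2+\log(N+1)+\varepsilon_i\log b.$$
Sum over $i<m$, using the chain rule, (6) and $\log K=N\log b$:
$$H(J\mid Y)\le m\log(2N+2)+\frac{3m\log b}{K}+\frac{m(\log b+\log2)}{N}=O(N^3\log N).\qquad∎$$

## 3. Return probabilities

In this section and the next, given $N\ge2$, we let $k$ be the least positive even integer with $\rho^k\le2^{-8N^3}$, and we take $\kappa=\mu^k$. Then $k\le CN^3$ and $H(\kappa)\le CN^3$. Give a word $\gamma$ the weight
$$w_r(\gamma)=\prod_j\big(r^k\kappa(\gamma_j)\big).$$
The words of length $i$ with product in a set $A$ have total weight $r^{ki}\mu^{ki}(A)$. A *loop* is a word with product $o$.

*Proof of Theorem C.* We may assume that $t$ is large. Put
$$N=\lceil(\log_2t)^{1/4}\rceil,\qquad T=\lfloor t/(2k)\rfloor,\qquad w=w_R,\qquad a_i=u_{ki}(o).$$
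By (1), the positive sequence $(a_i)$ is non-increasing, and $u_t(x)\le a_{2T}$.

Consider the pairs $(\alpha,\alpha')$ of words, each of length less than $T$, such that $\alpha\alpha'$ is a loop and no non-empty prefix of $\alpha'$ is a loop. Let $Q$ be the sum of $w(\alpha)w(\alpha')$ over these pairs. The pair of empty words shows that $Q\ge1$. Splitting an arbitrary second word at its longest loop prefix gives
$$T^2a_{2T}\le\sum_{0\le i,j<T}a_{i+j}\le G_R(o)\,Q.\tag{10}$$

Choose the following three objects independently:

- a pair $(\alpha,\alpha')$ as above, with probability $w(\alpha)w(\alpha')/Q$;
- a letter $g$ with law $\kappa$;
- a loop $\beta$ with length in $[T,2T)$, with probability $w(\beta)/A$, where $A=\sum_{T\le i<2T}a_i$.

Set
$$W=\alpha\,g\,\beta\,g^{-1}\alpha',\qquad J=\operatorname{len}\alpha+1.$$
The pair $(W,J)$ determines all three objects. Indeed, the displayed letter $g^{-1}$ is at the last position at which the partial product of $W$ equals $\bar\alpha$. By the equality case of (3) and the symmetry of $\kappa$,
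$$H(W,J)+\mathbb E\log w(W)=\log Q+\log A+2k\log R-H(\kappa).$$

On the other hand, $W$ is a loop with length in $[T,4T)$. Such loops have total weight at most $3A$, so $H(W)+\mathbb E\log w(W)\le\log(3A)$. Subtracting gives
$$\log Q\le\log3+H(\kappa)+H(J\mid W).$$
The first $T$ letters of $W$ are those of $\alpha g\beta$, and $\alpha,g,\beta$ are independent. Proposition 2.1 therefore gives
$$\log Q\le\log(1+H(\bar\alpha))+CN^3\log N.\tag{11}$$

It remains to bound $H(\bar\alpha)$. Let $f=\sum_{0\le i<T}u_{ki}$. Since $Q\ge1$, we have $\mathbb P(\bar\alpha=y)\le f(y)f(y^{-1})=f(y)^2$. Taking $D=2\sqrt{kT\log T}$ in (2) gives
$$\mathbb P(|\bar\alpha|>dD)\le4T^2e^{-D^2/(kT)}=4T^{-2}.$$
Also $|\bar\alpha|\le dkT$ always, so $\mathbb E|\bar\alpha|\le Ck\sqrt{T\log T}$. Applying (3) on $\Gamma$ with the summable weights $e^{-(v+1)|y|}$ gives $H(\bar\alpha)\le C(1+\mathbb E|\bar\alpha|)$.

Thus (11) yields $Q\le T^{1/2}\exp(CN^3\log N)$. By (10) and $T\ge t/(4k)$,
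$$u_t(x)\le a_{2T}\le t^{-3/2}\exp(CN^3\log N).\qquad∎$$

## 4. The Green function: proof of Theorem A(1)

Define
$$\omega_*(r)=\sup_{t,n\ge1}\frac1n\log\big(r^t\mu^t(B_n)\big).$$

**Elementary properties.** The triangle inequality gives $\mu^{t+t'}(B_{n+n'})\ge\mu^t(B_n)\mu^{t'}(B_{n'})$. Together with $\|u_{jt}\|_2\le1$, this yields
$$\big(r^t\mu^t(B_n)\big)^j\le r^{jt}\mu^{jt}(B_{jn})\le\min\big\{G_r(B_{jn}),(\#B_{jn})^{1/2}\big\}.$$
Letting $j\to\infty$, we get
$$\omega_*(r)\le\frac v2,\qquad\liminf_{n\to\infty}\frac1n\log G_r(B_n)\ge\omega_*(r).\tag{12}$$

As a function of $\log r\in[0,\log R]$, the finite function $\omega_*$ is a supremum of affine functions. It is therefore convex and lower semicontinuous, hence continuous on this closed interval. Moreover $\omega_*(1)=0$ and $\omega_*(r)\ge(\log r)/d$. Convexity now shows that $\omega_*$ is strictly increasing.

**The upper bound on balls.** Fix $n\ge2$, and put
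$$N=\lceil(4\log_2\#B_n)^{1/4}\rceil,\qquad T=2^{N^4}.$$
Then $2\le N\le Cn^{1/4}$ and $T\ge(\#B_n)^4$. Theorem C implies $u_t(x)\le Ct^{-5/4}$, so
$$\sum_{t\ge T}r^t\mu^t(B_n)\le C\,\#B_n\,T^{-1/4}\le C.$$

Let $V\ge1$ be the total $w_r$-weight of the words of length less than $T$ with product in $B_{n+dk}$. For $t<T$ and $i=\lceil t/k\rceil$, we have $i<T$ and $r^t\mu^t(B_n)\le r^{ki}\mu^{ki}(B_{n+dk})$. Hence
$$G_r(B_n)\le C+kV.\tag{13}$$

Let $m>T$. Choose $\alpha_1,\dots,\alpha_m$ among these words with law $w_r/V$, and letters $g_1,\dots,g_m$ with law $\kappa$, all independently. Put
$$W=\alpha_1g_1\cdots\alpha_mg_m,\qquad J_i=\operatorname{len}\alpha_i+1.$$
The word $W$ and the numbers $J_i$ determine all these choices. The equality case of (3) gives
$$H(W,J_1,\dots,J_m)+\mathbb E\log w_r(W)=m(\log V+k\log r)\ge m\log V.\tag{14}$$

The word $W$ has length in $[1,mT]$ and product in $B_{m(n+2dk)}$. By (3) and the definition of $\omega_*$,
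$$H(W)+\mathbb E\log w_r(W)\le\log(mT)+m(n+2dk)\,\omega_*(r).\tag{15}$$

The data $(W,J_1,\dots,J_{i-1})$ determine the suffix $\alpha_ig_i\cdots\alpha_mg_m$. For $i\le m-T$, at least $T$ letters follow $g_i$, so Proposition 2.1 applies to this suffix. Since $H(\bar\alpha_i)\le\log\#B_{n+dk}\le Cn$, it gives
$$H(J_i\mid W,J_1,\dots,J_{i-1})\le Cn^{3/4}\log n.$$
Each of the last $T$ indices contributes at most $\log T$. Therefore
$$H(J_1,\dots,J_m\mid W)\le Cmn^{3/4}\log n+T\log T.\tag{16}$$

Combine (14)–(16), divide by $m$, and let $m\to\infty$ with $n$ fixed. This gives
$$\log V\le(n+2dk)\,\omega_*(r)+Cn^{3/4}\log n.$$
Using (13), $k\le Cn^{3/4}$ and $0\le\omega_*\le v/2$, we conclude that
$$G_r(B_n)\le\exp\big(n\omega_*(r)+Cn^{3/4}\log n\big),\tag{17}$$
uniformly in $r\in[1,R]$.

**From balls to spheres.** For each $s\in B_1$ fix a time $t(s)$ with $\mu^{t(s)}(s)>0$. Then $G_r(xs)\ge cG_r(x)$ for all $x\in\Gamma$ and $s\in B_1$. Consequently $G_r(S_{n+1})\le CG_r(S_n)$, with $C\ge1$.

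For $\varepsilon>0$ consider the annulus
$$\mathcal A_n=\{x:n\le|x|\le(1+\varepsilon)n\}.$$
For large $n$ we have $G_r(\mathcal A_n)\ge e^{n\omega_*(r)}$. For $r>1$ this follows from (12), (17) and $\omega_*(r)>0$. For $r=1$ it holds because the random walk is transient and has bounded steps, so it must visit $\mathcal A_n$.

Also $G_r(\mathcal A_n)\le(1+\varepsilon n)C^{\varepsilon n}G_r(S_n)$. Letting $n\to\infty$ and then $\varepsilon\to0$ gives $\liminf n^{-1}\log G_r(S_n)\ge\omega_*(r)$. By (17), the limit exists and $\omega=\omega_*$. ∎

## 5. The trace: proof of Theorem A(2)

Fix $r\in(1,R]$ and write $\omega=\omega(r)>0$. Let $Z(A)$ be the total number of particles, over all generations, located in $A$. Then $\mathbb EZ(A)=G_r(A)$. By (17), Markov's inequality and Borel–Cantelli, almost surely
$$M_n\le Z(B_n)\le e^{\omega n+o(n)}.\tag{18}$$

Let $M_n'$ count the points of $S_n$ occupied in some generation at most $n^2$. We will prove that, almost surely on survival,
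$$\liminf_{n\to\infty}\frac1n\log M_n'\ge\omega.\tag{19}$$
Together with (18), this proves Theorem A(2).

We use the following *restart principle*. If the branching random walk has a property with positive probability, then almost surely on survival there is a particle whose descendant process, translated to start at $o$, has that property. This holds because the population tends to infinity on survival, and the particles of one generation start independent copies of the process.

**Lemma 5.1.** *Let $t,\ell\ge1$ and $1<a<r^t\mu^t(B_\ell)$. With positive probability, for all large $j$, generation $jt$ occupies at least $a^j$ distinct points of $B_{j\ell}$.*

*Proof.* Keep only the first $L$ children of each particle. Choose $L$ so large that the new mean $r'$ satisfies $\mathfrak m:=(r')^t\mu^t(B_\ell)>a$.

Call the initial particle good. Call a retained particle of generation $(j+1)t$ good if its ancestor in generation $jt$ is good and its displacement from that ancestor lies in $B_\ell$. Let $Z_j$ count the good particles in generation $jt$, all of which lie in $B_{j\ell}$. Then $(Z_j)$ is a Galton–Watson process with bounded offspring and mean $\mathfrak m>1$. So $Z_j/\mathfrak m^j$ has a positive limit with positive probability.

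Let $\Pi_j$ count the ordered pairs of good particles of generation $jt$ that share a position. Diagonal pairs contribute $\mathfrak m^j$ to its mean. Classify the other pairs by the least $i\in[1,j]$ for which their ancestors in generation $it$ differ.

The expected number of possible ancestor pairs is at most $L^t\mathfrak m^i$. Given such a pair, the two descendant processes are independent. The first has on average $\mathfrak m^{j-i}$ good descendants in generation $jt$. By (1), the second puts on average at most one particle of that generation at any given point. Hence
$$\mathbb E\Pi_j\le(1+jL^t)\,\mathfrak m^j.$$
By Borel–Cantelli, almost surely $\Pi_j\le j^3\mathfrak m^j$ for all large $j$. By Cauchy–Schwarz, the number of occupied points is at least $Z_j^2/\Pi_j$. Since $\mathfrak m>a$, the lemma follows. ∎

*Proof of (19).* Fix a small $\varepsilon>0$. By Theorem A(1), we can choose $t,\ell,a$ as in Lemma 5.1 with
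$$(1+\varepsilon)\frac{\log a}{\ell}>\omega.$$
By the restart principle, almost surely on survival there is $i$ such that, for all large $j$, generation $i+jt$ occupies at least $a^j$ points of $B_{di+j\ell}$.

Given $n$, take $j$ maximal with $di+j\ell\le(1+\varepsilon)n$. By (18), only a negligible fraction of these points lie in $B_n$. Thus, almost surely on survival, for all large $n$,
$$\text{some generation }t'\le n^2/2\text{ occupies at least }e^{\omega n}\text{ points of }\mathcal A_n.\tag{20}$$

Let $q_t(x)$ be the probability that $x$ is occupied in generation $t$. The branching property gives
$$q_{t+t'}(xy)\ge q_t(x)\,q_{t'}(y).\tag{21}$$
There is $c\in(0,1)$ with $q_{t(s)}(s)\ge c$ for all $s\in B_1$. For each $x\in\mathcal A_n$, fix a point $x'\in S_n$ within word distance $\varepsilon n$ of $x$. By (21), a particle at $x$ has, with probability at least $c^{\varepsilon n}$, a descendant (possibly itself) at $x'$ within $C\varepsilon n$ generations. Call this a success.

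Fix $n$ and $t'\le n^2/2$, and condition on the process up to generation $t'$. If that generation occupies at least $e^{\omega n}$ points of $\mathcal A_n$, choose one particle at each of them. Their successes are independent, and the expected number of successes is at least $E_n=e^{\omega n}c^{\varepsilon n}$. By Chebyshev's inequality, the probability of fewer than $E_n/2$ successes is at most $4/E_n$.

For small $\varepsilon$, this bound is summable over $n$ and $t'\le n^2/2$. By Borel–Cantelli and (20), almost surely on survival,
$$M_n'\ge\frac{e^{\omega n}c^{\varepsilon n}}{2\,\#B_{\varepsilon n}}\qquad\text{for all large }n.$$
Here we used that at most $\#B_{\varepsilon n}$ points $x$ share the same $x'$. Letting $\varepsilon\to0$ along a sequence proves (19). ∎

## 6. The limit set: proof of Theorem B

### The upper bound for $r<R$

Since $r\rho<1$, we can choose $c>0$ with $\sum_t(r\rho)^t\,\#B_{ct}<\infty$. By (1), this sum bounds the expected number of particles whose position $x$ and generation $t$ satisfy $|x|\le ct$. So almost surely there are only finitely many such particles. Let $n$ be so large that they all lie in $B_n$ and have generation at most $n/c$. Then every particle in $B_n$ has generation at most $n/c$.

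Let $\mathcal F_n$ consist of the particles located in $B_n$, together with all their ancestors. By (18),
$$\#\mathcal F_n\le(1+n/c)\,Z(B_n)\le e^{\omega n+o(n)}.$$

A particle of generation $t$ outside $\mathcal F_n$ is at word distance at least $\max(n,ct)$ from $o$. Its Floyd distance from its parent is therefore at most $d\lambda^{\max(n,ct)-d}$. Following ancestral lines, we see that every particle is within Floyd distance
$$\sum_{t\ge1}d\lambda^{\max(n,ct)-d}\le Cn\lambda^n$$
of a particle of $\mathcal F_n$.

So $\Lambda$ is covered by $e^{\omega n+o(n)}$ closed balls of radius $Cn\lambda^n$. Its upper box dimension is at most $\omega/\log(1/\lambda)$.

### The lower bound for $r\le R$

Left translations extend to homeomorphisms of $\overline\Gamma$, and
$$\delta(xy,xz)\ge\lambda^{|x|}\delta(y,z).\tag{22}$$
We use two results of Karlsson [10].

- For every $\varepsilon>0$ there is $D$ such that every word geodesic joining two points of $\Gamma$ at Floyd distance greater than $\varepsilon$ meets $B_D$.
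- If $\partial_\lambda\Gamma$ has at least three points, then $\Gamma$ acts on it as a non-elementary convergence group. Such a group has no global fixed point [18].

**Choosing a set of contractions.** No point of the compact space $\overline\Gamma$ is fixed by all generators. So there is $\varepsilon>0$ with
$$\max_{s\in B_1}\delta(sz,z)\ge14\varepsilon\qquad(z\in\overline\Gamma).$$
Let $D$ correspond to this $\varepsilon$.

Let $x\in S_n$. By the triangle inequality, there is $s\in B_1$, possibly $s=o$, such that $a=sx$ satisfies $\delta(a,x^{-1})\ge7\varepsilon$. Also $\delta(a^{-1},x^{-1})\le\lambda^{n-1}$. Hence $\delta(a,a^{-1})\ge6\varepsilon$ when $n$ is large.

By (21), $q_{t+t(s)}(a)$ is at least a constant times $q_t(x)$. The map $(t,x)\mapsto(t+t(s),a)$ is at most $\#B_1$-to-one. By (19),
$$\sum_{t\le n^2}\sum_{x\in S_n}q_t(x)\ge\mathbb EM_n'\ge e^{\omega n-o(n)}.$$

Fix a finite cover of $\overline\Gamma$ by sets of diameter at most $\varepsilon$. Fix also a finite colouring of $\Gamma$ in which distinct points within word distance $4D$ have different colours. Apply the pigeonhole principle to the time, the length of $a$, the cover and the colour. For every large $n$ we obtain a time $t$, a length $\ell\in\{n-1,n,n+1\}$ and a set $A\subset S_\ell$ such that:

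- $\mathfrak m:=\sum_{a\in A}q_t(a)\ge e^{\omega n-o(n)}$;
- $A$ has Floyd diameter at most $\varepsilon$, and $\delta(a,a^{-1})\ge6\varepsilon$ for every $a\in A$;
- distinct elements of $A$ are at word distance greater than $4D$.

**Disjoint nested images.** Let $U\subset\overline\Gamma$ be the closed ball of radius $2\varepsilon$ about a point of $A$, so that $A\subset U$. For $a\in A$ define the open set
$$\mathcal C(a)=\{ay:y\in\overline\Gamma,\ \delta(a^{-1},y)>\varepsilon\}.$$
Every $y\in U$ satisfies $\delta(a^{-1},y)\ge3\varepsilon$, so $aU\subset\mathcal C(a)$.

If $z\in\mathcal C(a)\cap\Gamma$, then every word geodesic from $o$ to $z$ passes within distance $D$ of $a$. This has three consequences when $n$ is large.

First, $\delta(a,z)\le\big(D+(1-\lambda)^{-1}\big)\lambda^{\ell-D}\le\varepsilon$. Since $\Gamma$ is dense and $\mathcal C(a)$ is open, $\mathcal C(a)\subset U$.

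Second, the sets $\mathcal C(a)$ are pairwise disjoint. Otherwise two of them would share a point of $\Gamma$, and one geodesic from $o$ would pass within distance $D$ of two distinct elements of $A$. These elements have the same length, so their word distance would be at most $4D$.

Third, $|ay|\ge\ell+|y|-2D$ for every $y\in U\cap\Gamma$.

Thus the compact sets $aU$, $a\in A$, are disjoint subsets of $U$. Let $\delta_0>0$ be the least distance between two of them. For any sequence $a_1,a_2,\dots$ in $A$, induction gives
$$|a_1\cdots a_j|\ge j(\ell-2D),\qquad a_1\cdots a_j\in a_1\cdots a_iU\quad(j>i).\tag{23}$$

**The random Cantor set.** Select the initial particle. Given a selected particle at $y$, consider each $a\in A$ for which it has a descendant at $ya$ exactly $t$ generations later. Select one such descendant, by a rule using only those $t$ generations, and label it $a$. The selected particles form a Galton–Watson tree with bounded offspring and mean $\mathfrak m>1$.

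Put two rays of this tree at distance $\lambda^{\ell j}$ when their longest common initial segment has $j$ labels. By the theorem of Hawkes [7] and Lyons [13], almost surely on survival of the tree, the space of rays has Hausdorff dimension
$$\frac{\log\mathfrak m}{\ell\log(1/\lambda)}.\tag{24}$$

To a ray with labels $a_1,a_2,\dots$, assign an accumulation point of the sequence $a_1\cdots a_j\in\mathcal P$. By (23), this point lies in $\Lambda$ and in $a_1\cdots a_iU$ for every $i$. By (22), two rays at distance $\lambda^{\ell j}$ are sent to points at Floyd distance at least $\delta_0\lambda^{\ell j}$. The assignment is therefore injective with Lipschitz inverse.

It follows that, with positive probability, the Hausdorff dimension of $\Lambda$ is at least (24). Translations are bi-Lipschitz, so the restart principle gives the same bound almost surely on survival. Letting $n\to\infty$ yields $\dim_H\Lambda\ge\omega/\log(1/\lambda)$. Hausdorff dimension is at most lower box dimension, so Theorem B follows. ∎
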